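\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Classification of Prandtl singularities on an axis]
{Prandtl Singularities on a Symmetry Axis:\\ Classification and Dynamical Selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper classifies the finite-time singularities of the unsteady Prandtl system on an axis of symmetry, where the system reduces to the nonlocal parabolic equation of E and Engquist. The outer flow is arbitrary, and the data need not be analytic or close to any profile. Every singular solution grows like $(T-t)^{-1}$, stays bounded at each finite distance from the wall, and splits into finitely many self-similar plateaus that escape to infinity. Each plateau has width of order $(T-t)^{-1+1/(2k)}$ for a positive integer $k$, and every $k$ occurs. Under a steady outer flow, all singular solutions with a single initial hump have $k=1$. They therefore follow the pattern constructed perturbatively by Collot, Ghoul, Ibrahim and Masmoudi.

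The maximum principle propagates a one-sided bound on the time derivative along particle paths. At fixed time this bound gives a gradient estimate, which allows the Lagrangian description to be continued to the singular time. A Riccati inequality for a logarithmic derivative then excludes infinitely flat singularities, and weighted barriers determine the profile.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with singularity formation in the unsteady Prandtl system
\begin{equation}\label{eq:prandtl}
\left\{
\begin{aligned}
&\partial_tu+u\partial_xu+v\partial_yu-\partial_{yy}u=\partial_tU+U\partial_xU,\\
&\partial_xu+\partial_yv=0,\\
&(u,v)|_{y=0}=(0,0),\qquad \lim_{y\to+\infty}u=U(t,x),
\end{aligned}
\right.
\end{equation}
in the half-plane $y>0$. Suppose that $u$ and $U$ are odd in $x$, and set
\[
a(t,y)=-\partial_xu(t,0,y),\qquad A(t)=-\partial_xU(t,0),\qquad P=A'-A^2 .
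\]
The trace $a$ solves the closed problem
\begin{equation}\label{eq:axis}
\left\{
\begin{aligned}
&\partial_ta+f\partial_ya=\partial_{yy}a+a^2+P(t),\qquad f(t,y)=\int_0^ya(t,y')\,dy',\\
&a(t,0)=0,\qquad \lim_{y\to+\infty}a(t,y)=A(t),\qquad a(0,y)=a_0(y).
\end{aligned}
\right.
\end{equation}
Conversely, for every solution of \eqref{eq:axis} the field $(-xa,f)$ solves both \eqref{eq:prandtl} and the Navier--Stokes equations with a no-slip wall. Positive values of $a$ describe two streams that collide on the axis and push fluid away from the wall.

For monotone velocity profiles, \eqref{eq:prandtl} has a well-developed theory. It begins with the work of Oleinik \cite{OS}, and global results under a favorable or vanishing pressure gradient are proved in \cite{XZ,XZZ,JLY}. Gao, Tao, Xin, Yau and Zhao \cite{GTXYZ} recently showed that time-monotone semi-similar flows with $U=x^m$, $m\geq1$, converge to the Falkner--Skan profile and are nonlinearly stable. Their case $m=1$ is \eqref{eq:axis} with $A=-1$. An adverse pressure gradient can destroy monotonicity \cite{WZ}, and without monotonicity the linearized system is ill-posed in Sobolev spaces \cite{GD}.

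Van Dommelen and Shen \cite{DS} observed numerically that an unsteady layer can erupt in finite time. For the formal theory, including symmetric collisions, see \cite{BZ,DC}. E and Engquist \cite{EE} gave the first proof of blow-up, by studying \eqref{eq:axis} with $A=0$. Kukavica, Vicol and Wang \cite{KVW} treated a nontrivial outer flow. Both proofs argue by contradiction and give no description of the singularity.

The closest earlier work is that of Collot, Ghoul, Ibrahim and Masmoudi \cite{CGIM}. They constructed an open set of data, near a prescribed profile, for which the solution of \eqref{eq:axis} forms a $\cos^2$-shaped plateau of height $(T-t)^{-1}$ and width of order $(T-t)^{-1/2}$. They also described a countable family of flatter profiles and the associated unstable regimes. The $\cos^2$ profile had appeared in the work of Galaktionov and V\'azquez \cite{GV} on symmetric solutions of a free-boundary problem for the same equation. Singularities of the inviscid Prandtl system were analyzed in Lagrangian variables in \cite{CGM}.

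To our knowledge, the behavior of a general singular solution of \eqref{eq:axis} has remained open. There are three questions. The first is whether the profiles of \cite{CGIM} are the only ones. The second is whether a singularity can form at finite height, or on a whole interval of particles. The third is which large data select the stable pattern. Viscosity must enter the answer although it disappears from the limiting profiles: in the inviscid equation, smooth data with a flat maximum blow up on an interval of particles.

\medskip
\noindent\textbf{The result in brief.}
Every singularity of \eqref{eq:axis} is carried by finitely many particles, and each of them produces one of the profiles of \cite{CGIM}. All of these profiles occur. Under a steady outer flow, the profile of order $k$ requires at least $k$ humps in the initial datum.

\subsection{Classification of singular solutions}

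Throughout, $A\in C^\infty([0,+\infty))$. Put
\[
\|g\|_*=\sup_{y\geq0}\,(1+y)^2\bigl(|g|+|g'|+|g''|\bigr).
\]
A smooth function $a_0$ is called \emph{admissible} if
\[
a_0(0)=0,\qquad a_0''(0)=-P(0),\qquad \|a_0-A(0)\|_*<+\infty .
\]
It generates a unique maximal solution on an interval $[0,T)$; see Appendix~\ref{app}. The solution is \emph{singular} if $T<+\infty$.

For an integer $k\geq1$, let
\[
I_k(s)=\int_0^s\frac{dr}{1+r^{2k}},\qquad d_k=I_k(+\infty)=\frac{\pi}{2k\sin(\pi/2k)},
\]
and define a continuous even function $F_k$ by
\[
F_k(I_k(s))=\frac1{1+s^{2k}}\quad(s\in\mathbb R),\qquad F_k=0\quad\text{outside }(-d_k,d_k).
\]
Up to a dilation, these are the profiles of \cite{CGIM}. In particular, $F_1=\cos^2$ on $[-\pi/2,\pi/2]$.

\begin{theorem}\label{thm:class}
Let $a$ be a singular solution of \eqref{eq:axis} with admissible initial datum. Then
\begin{equation}\label{eq:rate}
\sup_{y\geq0}a(t,y)=\frac1{T-t}+O(T-t).
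\end{equation}
There exist an integer $J\geq1$, integers $k_1,\dots,k_J\geq1$, constants $\mu_1,\dots,\mu_J>0$ and particle paths $y_1(t)<\dots<y_J(t)$, $y_j'=f(t,y_j)$, with the following properties. Put
\[
\lambda_j(t)=\mu_j(T-t)^{-1+\frac1{2k_j}} .
\]
Then, as $t\uparrow T$,
\begin{gather}
\sup_{y\geq0}\Bigl|(T-t)a(t,y)-\sum_{j=1}^JF_{k_j}\Bigl(\frac{y-y_j(t)}{\lambda_j(t)}\Bigr)\Bigr|\longrightarrow0,\label{eq:profile}\\
y_j(t)=(1+o(1))\Bigl(d_{k_j}\lambda_j(t)+2\sum_{i<j}d_{k_i}\lambda_i(t)\Bigr).\label{eq:location}
\end{gather}
Moreover, $a(t,\cdot)$ converges locally uniformly on $[0,+\infty)$ to a continuous function $a^*$, and
\begin{equation}\label{eq:final}
a^*(y)=(1+o(1))\Bigl(\frac{(2k_1-1)y}{\mu_1}\Bigr)^{\frac{2k_1}{2k_1-1}},\qquad y\to+\infty .
\end{equation}
\end{theorem}

We call $(k_1,\dots,k_J)$ the \emph{pattern} of the solution and $k_1+\dots+k_J$ its \emph{total order}.

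\subsection{Selection, stability and realization of patterns}

The next theorem bounds the total order in terms of the initial datum. Its first part covers every steady outer flow.

\begin{theorem}\label{thm:select}
Let $a$ be a singular solution with admissible initial datum $a_0$.

\emph{(i)} Assume that $A\geq0$ on $[0,T]$, or that $A'\leq A^2$ on $[0,T]$. If the set $\{a_0>c\}$ has at most $N_0$ components for every $c>\max\{0,A(0)\}$, then the total order is at most $N_0$. In particular, if $N_0=1$, there is $\mu>0$ such that
\[
(T-t)a(t,y)-\sin^2\Bigl(\frac{y\sqrt{T-t}}{\mu}\Bigr)\mathbf 1_{\{y\sqrt{T-t}\leq\pi\mu\}}\longrightarrow0
\]
uniformly in $y\geq0$.

\emph{(ii)} For any $A$, every admissible datum sufficiently close to $a_0$ in $\|\cdot\|_*$ generates a singular solution whose total order does not exceed that of $a$. In particular, the pattern $(1)$ is stable at every solution that has it.
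\end{theorem}

No profile can be removed from the list in Theorem~\ref{thm:class}.

\begin{theorem}\label{thm:exist}
For every $A$ and every integer $k\geq1$, there is an admissible datum whose solution is singular with pattern $(k)$.
\end{theorem}

\begin{remark}[Scope]
The theorems describe the trace of any smooth odd solution of \eqref{eq:prandtl} whose trace lies in the above class and which exists until that trace blows up. They do not describe singularities away from the axis. We also do not prove that the pattern $(1)$ is dense among singular data with several humps.
\end{remark}

\medskip
\noindent\textit{Proof strategy.}
We start from a one-sided bound, as \cite{GTXYZ} does for relaxation to a steady state. There, the maximum principle preserves the sign of a time derivative. At fixed time that sign becomes a Riccati inequality for a logarithmic derivative. The resulting gradient bound excludes thin layers at the degenerate edge of the Crocco domain, and weighted barriers complete the argument.

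In our setting the one-sided quantity is the time derivative along particles:
\[
(\partial_t+f\partial_y)a-a^2-P\geq-B .
\]
In the Crocco variables $\eta=a$, $w=\partial_ya$ on a monotone branch, this reads $w\partial_\eta w\geq-B$. The degenerate edge is now the maximum $M(t)$ of $a$, and the gradient bound takes the form $w^2\leq2B(M-\eta)$. A maximum principle for the same second derivative was used by Chen and Okamoto \cite{CO} for the Proudman--Johnson equation; compare also \cite{GV}. These estimates show that the inverse Jacobian $\rho$ of the particle map extends to $t=T$. As in the Lagrangian theories of \cite{DC,CGM}, the singularity is determined by the zeros of $\rho(T,\cdot)$.

The main difficulty is to show that these zeros have finite order. Let $G$ be a positive solution of the adjoint transport--diffusion equation. The function
\[
q=\partial_y\Bigl(f+2\frac{\partial_yG}{G}\Bigr)
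\]
satisfies a Riccati equation whose source is exactly $2a^2+P$. The rate \eqref{eq:rate} therefore gives $q\geq-2/(T-t)-O(T-t)$. We insert this bound into a frequency argument of the type introduced by Poon \cite{Poon}, where it plays the role of Hamilton's Harnack estimate \cite{Ham}. It follows that $a$ cannot be closer than $e^{-C/(T-t)}$ to the spatially constant singular solution. This is enough to localize the equation and extract a leading Hermite mode, in the manner of Herrero and Vel\'azquez \cite{HV}. Barriers then carry that mode to the final time.

Section~\ref{sec:apriori} contains the one-sided estimates and the Lagrangian description. Section~\ref{sec:order} determines the order of a singular particle. Theorem~\ref{thm:class} is proved in Section~\ref{sec:euler}, and Theorems~\ref{thm:select} and~\ref{thm:exist} in Section~\ref{sec:select}. Appendix~\ref{app} records the standard parabolic facts that we use.

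\section{Time monotonicity and singular particles}\label{sec:apriori}

Write
\[
D=\partial_t+f\partial_y,\qquad w=a_y,\qquad \theta=a_{yy}=Da-a^2-P,\qquad M(t)=\sup_{y\geq0}a(t,y).
\]
Differentiation of \eqref{eq:axis} gives
\begin{equation}\label{eq:wtheta}
Dw=w_{yy}+aw,\qquad D\theta=\theta_{yy}+w^2,\qquad \theta(t,0)=-P(t).
\end{equation}
For a singular solution we put
\[
\sigma=T-t,\qquad \Lambda=1+|\log\sigma| .
\]

\subsection{A priori estimates}

Fix $T_0>0$ and $B\geq\max\{1,T_0\}$ such that
\begin{equation}\label{eq:B}
|A|+|P|\leq B\ \text{ on }[0,T_0],\qquad |a_0''|\leq B,\qquad a_0\geq-B .
\end{equation}
In Propositions~\ref{prop:apriori} and~\ref{prop:rho}, the constant $C$ depends only on $B$. In particular, it does not depend on $\sup a_0$.

\begin{proposition}\label{prop:apriori}
For $t<\min\{T,T_0\}$, one has $\theta\geq-B$, $a\geq-2B^2$, and
\begin{equation}\label{eq:gradient}
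w^2\leq2B(M-a)\qquad\text{wherever }w\geq0\text{ or }a>0 .
\end{equation}
If $M(t)\geq2B$ and $t+2/M(t)\leq T_0$, then $T\leq t+2/M(t)$. If $T\leq T_0$, then
\begin{equation}\label{eq:apriori}
|M-\sigma^{-1}|\leq C\sigma,\qquad |w|\leq C\sigma^{-1/2},\qquad |\theta|\leq C\Lambda .
\end{equation}
\end{proposition}

\begin{proof}
The maximum principle, applied to \eqref{eq:wtheta} and to $Da-a_{yy}\geq-B$, gives the first two bounds. Hence
\[
M\geq a(t,y+h)\geq a(t,y)+w(t,y)h-\tfrac B2h^2,\qquad h\geq-y .
\]
The choice $h=w/B$ gives \eqref{eq:gradient}. This choice is allowed unless $w<-By$, and in that case $h=-y$ shows that $a(t,y)\leq0$.

When $M>B$, the supremum is attained at an interior point, where $-B\leq\theta\leq0$. Thus the locally Lipschitz function $M$ satisfies $|M'-M^2|\leq2B$ almost everywhere on $\{M>B\}$. Once $M\geq2B$, the function $M$ increases and
\[
|(1/M)'+1|\leq2B/M^2\leq\tfrac12 .
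\]
This proves the bound for $T$. Suppose now that $T\leq T_0$. Since $a$ is bounded below, $M\to+\infty$ as $t\uparrow T$. Where $M\geq2B$, integration from $T$ gives first $\sigma/2\leq1/M\leq3\sigma/2$ and then $|1/M-\sigma|\leq C\sigma^3$. Where $M<2B$, we have $\sigma\geq1/(3B)$. The first estimate in \eqref{eq:apriori} follows in both cases.

Let $\Theta(t)=\max\{B,\sup_y\theta\}$. At a point where $w<0$ and $a\leq0$, take $h=-w/\Theta$ in
\[
-2B^2\leq a(t,y+h)\leq wh+\tfrac12\Theta h^2 .
\]
This gives $w^2\leq4B^2\Theta$. Together with \eqref{eq:gradient}, it shows that $w^2\leq C(\sigma^{-1}+\Theta)$ everywhere. By \eqref{eq:wtheta},
\[
\Theta(t)\leq B+C\int_0^t\Bigl(\frac1{T-t'}+\Theta(t')\Bigr)dt' .
\]
Gronwall's inequality yields $\Theta\leq C\Lambda$, and the bound for $w$ follows.
\end{proof}

\subsection{The particle map at the singular time}

Assume that $T\leq T_0$. Define
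\[
\partial_t\Phi=f(t,\Phi),\qquad \Phi(0,Y)=Y,\qquad \rho=1/\partial_Y\Phi .
\]
For $t<T$, the map $\Phi(t,\cdot)$ is a diffeomorphism of $[0,+\infty)$. We use the same letter for a function of $(t,y)$ and for its composition with $\Phi$. In the variables $(t,Y)$ we have $D=\partial_t$ and $\partial_y=\rho\,\partial_Y$, and
\begin{equation}\label{eq:rho}
\rho_t=-a\rho,\qquad \rho_{tt}=-(P+\theta)\rho,\qquad \rho|_{t=0}=1 .
\end{equation}

\begin{proposition}\label{prop:rho}
One has $|\rho_{tt}|\leq C\Lambda$ and $|\rho_Y|\leq C$. The functions $\rho$ and $\rho_t$ extend continuously to $[0,T]\times[0,+\infty]$. The set of singular particles
\[
\Sigma=\{Y:\rho(T,Y)=0\}
\]
is a nonempty compact subset of $(0,+\infty)$, and $\rho_t(T,\cdot)<0$ on $\Sigma$.
\end{proposition}

\begin{proof}
Since $a$ is bounded below, $\rho(t,Y)\leq C\rho(t',Y)$ for $t'\leq t$. In particular $\rho\leq C$, which gives the bound for $\rho_{tt}$. Differentiating $\log\rho=-\int_0^ta\,dt'$, we obtain
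\[
|\rho_Y(t,Y)|=\Bigl|\int_0^t\frac{\rho(t,Y)}{\rho(t',Y)}\,w(t',Y)\,dt'\Bigr|\leq C\int_0^t(T-t')^{-1/2}dt'\leq C .
\]
The functions $\rho,\rho_t$ are continuous on $[0,T)\times[0,+\infty]$, with $\rho(t,0)=1$ and $\rho(t,+\infty)=\exp(-\int_0^tA)$. Since $\Lambda$ is integrable, they converge uniformly as $t\uparrow T$. If $\Sigma$ were empty, $a=-\rho_t/\rho$ would be bounded. Finally, $\rho$ and $\rho_t$ cannot vanish together, by uniqueness for the second-order linear equation in \eqref{eq:rho}, whose coefficient is integrable.
\end{proof}

From here to the end of Section~\ref{sec:euler}, constants may depend on the solution. Fix $Y_0\in\Sigma$ and set
\[
m=-\rho_t(T,Y_0)>0,\qquad \xi=Y-Y_0,\qquad y_0(t)=\Phi(t,Y_0).
\]
Near $(T,Y_0)$ the function $b=1/a=-\rho/\rho_t$ is continuous up to $t=T$. Put
\[
Z(Y)=b(T,Y)\geq0 .
\]
Since $\rho_t$ is close to $-m$, both $\rho$ and $b$ are comparable to $\sigma+Z$ there. Integrating $b_t=-1-(P+\theta)b^2$ from $T$, and using the bound for $\rho_Y$, we get
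\begin{equation}\label{eq:b}
b=\sigma+Z+O\bigl(\sigma\Lambda(\sigma+Z)^2\bigr),\qquad \rho=(m+o(1))b,\qquad b\leq C(\sigma+|\xi|)
\end{equation}
as $(\sigma,\xi)\to(0,0)$. In particular, $a(t,y_0)=\sigma^{-1}+O(\sigma\Lambda)$. Then \eqref{eq:gradient} gives $w(t,y_0)^2\leq C\sigma\Lambda$. Since $\theta\geq-B$ and $a\leq M$, it follows that
\begin{equation}\label{eq:flat}
|a(t,y)-\sigma^{-1}|\leq C\bigl(\sigma\Lambda+(y-y_0(t))^2\bigr),\qquad y_0(t)\geq c\,\sigma^{-1/2}
\end{equation}
for $t$ near $T$. The second inequality follows from the first at $y=0$.

\section{The order of a singular particle}\label{sec:order}

We compare $a$ with the spatially constant solution that blows up at the same time. Let
\begin{equation}\label{eq:beta}
\beta'=-1-P\beta^2,\qquad \beta(T)=0,\qquad \bar a=1/\beta .
\end{equation}
Then $\bar a'=\bar a^2+P$ and $\bar a=\sigma^{-1}+O(\sigma)$ near $T$. The difference $E=\bar a-a$ satisfies
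\begin{equation}\label{eq:E}
DE=E_{yy}+(a+\bar a)E .
\end{equation}

\subsection{A Riccati inequality and a lower bound}

\begin{proposition}\label{prop:lower}
There exists $K>0$ such that, for all $t$ close to $T$,
\[
\int_{|y-y_0(t)|\leq K}E(t,y)^2\,dy\geq e^{-K/\sigma}.
\]
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1. Extension to the line.}
Let $\chi$ be smooth, with $\chi=0$ for $y\leq1/2$ and $\chi=1$ for $y\geq1$. Define on $\mathbb R$
\[
\tilde f=\chi f,\qquad \tilde E=\bar a-\chi a,\qquad \Gamma=\partial_y\bigl(\tilde f_t+\tilde f\tilde f_y-\tilde f_{yy}\bigr).
\]
For $y\geq1$, equation \eqref{eq:axis} gives $\Gamma=2a^2+P$. For $0\leq y\leq1$, \eqref{eq:apriori} and the wall condition give
\[
|f|+|a|+|w|+|\theta|\leq C\sigma^{-1/2},\qquad |a_t|+|f_t|\leq C\sigma^{-1}.
\]
Fix $t_0$ sufficiently close to $T$. For $t\geq t_0$ and $y\leq1$ we then have $\tilde E\geq1/(2\sigma)$, $|\Gamma|\leq C/\sigma$ and $\tilde E_t+\tilde f\tilde E_y-\tilde E_{yy}=O(\sigma^{-2})$. Consequently, on $[t_0,T)\times\mathbb R$,
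\begin{equation}\label{eq:extended}
\begin{gathered}
\tilde E_t+\tilde f\tilde E_y=\tilde E_{yy}+V\tilde E,\qquad |V|+|\tilde E|\leq C/\sigma,\\
\Gamma\leq2\sigma^{-2}+C,\qquad \tilde f_y\geq-C\sigma^{-1/2}.
\end{gathered}
\end{equation}
We may also assume that $y_0\geq1$ and $\tilde f_y\geq-1/\sigma$ for $t\geq t_0$.

\medskip\noindent\textbf{Step 2. The Riccati inequality.}
Fix $t_1\in(t_0,T)$ and put $\sigma_1=T-t_1$. Unless stated otherwise, the constants below are independent of $t_1$. Let $G>0$ be the bounded solution on $[t_0,t_1]\times\mathbb R$ of
\[
G_t+G_{yy}+(\tilde fG)_y=0,\qquad
G(t_1,y)=c_1\exp\Bigl(-\frac{\sqrt{1+(y-y_0(t_1))^2}-1}{2\sigma_1}\Bigr).
\]
Here $c_1$ is chosen so that $\int G(t_1,y)\,dy=1$; thus $c_1\leq\sigma_1^{-1/2}$. The $y$-derivatives of $\tilde f$ are bounded on this slab. By comparison, $G$ decays faster than any power of $y$. Comparing the equations for $G_y$ and $G_{yy}$ with multiples of $G$, we also obtain $|G_y|+|G_{yy}|\leq C(t_1)G$. These facts justify the maximum principle and the integrations by parts below. For smooth $\varphi$ with derivatives of polynomial growth,
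\begin{equation}\label{eq:duality}
\frac d{dt}\int\varphi G\,dy=\int(\varphi_t+\tilde f\varphi_y-\varphi_{yy})G\,dy .
\end{equation}
In particular, $G$ has unit mass.

Put $p=\tilde f+2G_y/G$ and $q=p_y$. The equation for $G$ gives
\[
p_t+pp_y+p_{yy}=\tilde f_t+\tilde f\tilde f_y-\tilde f_{yy}.
\]
Differentiate in $y$ and use $\sigma$ as the time variable. By \eqref{eq:extended},
\[
q_\sigma-q_{yy}-pq_y=q^2-\Gamma\geq q^2-2\sigma^{-2}-C .
\]
The function $-2/\sigma-C\sigma$ is a subsolution, and $q\geq\tilde f_y-1/\sigma_1\geq-2/\sigma_1$ at $t=t_1$. Hence
\begin{equation}\label{eq:riccati}
q=\tilde f_y+2(\log G)_{yy}\geq-\frac2\sigma-C\sigma\qquad\text{on }[t_0,t_1]\times\mathbb R .
\end{equation}

We next bound $G(t_0,\cdot)$ from below. By \eqref{eq:duality}, the moment $m_2=\int(y-y_0)^2G\,dy$ satisfies
\[
m_2'=2\int(y-y_0)\bigl(\tilde f(t,y)-\tilde f(t,y_0)\bigr)G\,dy-2\geq-C\sigma^{-1/2}m_2-2 .
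\]
Since $m_2(t_1)\leq C$, we have $m_2(t_0)\leq C$. Thus $G(t_0,y_*)\geq c$ at a maximum point $y_*$. By \eqref{eq:riccati},
\[
G(t_0,y)\geq c\,e^{-C(y-y_*)^2}.
\]
The moment bound now forces $|y_*|\leq C$. Therefore $G(t_0,\cdot)\geq c$ on $[-1,0]$.

\medskip\noindent\textbf{Step 3. The frequency.}
Use the inner product of $L^2(G\,dy)$, and set
\[
H=\|\tilde E\|^2,\qquad I=\|\tilde E_y\|^2,\qquad N=I/H,\qquad \mathcal S\varphi=G^{-1}(G\varphi_y)_y .
\]
We have $H>0$ because $\tilde E>0$ for $y\leq1$. By Step~2, $H(t_0)\geq c$ and $N(t_0)\leq C$. Integration by parts gives
\[
\|\tilde E_{yy}\|^2=\|\mathcal S\tilde E\|^2+\int(\log G)_{yy}\tilde E_y^2G\,dy .
\]
Hence \eqref{eq:duality} and \eqref{eq:extended} imply
\begin{align*}
H'&=2\langle\mathcal S\tilde E+V\tilde E,\tilde E\rangle,\\
I'&=-2\langle\mathcal S\tilde E+V\tilde E,\mathcal S\tilde E\rangle-\int(q+\tilde f_y)\tilde E_y^2G\,dy .
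\end{align*}
The function $r=\mathcal S\tilde E+N\tilde E$ is orthogonal to $\tilde E$. Thus
\[
HN'=-2\|r\|^2-2\langle V\tilde E,r\rangle-\int(q+\tilde f_y)\tilde E_y^2G\,dy .
\]
By \eqref{eq:riccati} and \eqref{eq:extended},
\[
N'\leq\Bigl(\frac2\sigma+C\sigma^{-1/2}\Bigr)N+\frac C{\sigma^2}.
\]
It follows that $\sigma^2N\leq C$. Then $(\log H)'\geq-2N-C/\sigma\geq-C\sigma^{-2}$, and so
\[
H(t_1)\geq e^{-C/\sigma_1}.
\]
The region $|y-y_0(t_1)|\geq K$ contributes at most $C\sigma_1^{-3/2}e^{-(K-1)/(2\sigma_1)}$ to $H(t_1)$. In the remaining region $G\leq\sigma_1^{-1/2}$, and $\tilde E=E$ when $t_1$ is near $T$. Taking $K$ large proves the proposition.
\end{proof}

\subsection{The leading mode}

Introduce the variables
\[
X=\sqrt{3/\sigma}\,(y-y_0(t)),\qquad \tau=-3\log\sigma,\qquad \phi(\tau,X)=\sigma^2E(t,y).
\]
The operator $\mathcal L=\partial_{XX}-\frac X2\partial_X$ is self-adjoint in $L^2(e^{-X^2/4}dX)$. Its spectrum consists of the simple eigenvalues $-n/2$, $n\geq0$. The monic eigenfunction $h_n$ is a Hermite polynomial of degree $n$ with $n$ simple real zeros.

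\begin{proposition}\label{prop:mode}
There exist an integer $n\geq0$ and a constant $c_0\neq0$ such that
\[
\sigma^{-3n/2}\phi(\tau,\cdot)\longrightarrow c_0h_n\qquad\text{in }C^1_{\rm loc}(\mathbb R)\quad\text{as }\tau\to+\infty .
\]
\end{proposition}

\begin{proof}
Equation \eqref{eq:E} becomes
\begin{gather*}
\phi_\tau=\mathcal L\phi-\mathcal B\phi_X+\mathcal V\phi,\\
\mathcal B=\frac13\int_0^X(\sigma a-1)\,dX',\qquad \mathcal V=\frac13(\sigma a+\sigma\bar a-2).
\end{gather*}
By \eqref{eq:flat}, the interval $|X|\leq2\sigma^{-3/5}$ lies in the physical domain for large $\tau$, and $|\sigma a-1|\leq C\sigma^2(\Lambda+X^2)$. On this interval, therefore,
\[
|\mathcal B|+|\mathcal V|\leq C\sigma^{1/5},\qquad |\phi|+|\phi_X|\leq C .
\]
Let $\hat\phi=\zeta(\sigma^{3/5}X)\phi$, where $\zeta$ is a smooth cutoff equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. In the norm of $L^2(e^{-X^2/4}dX)$,
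\[
\hat\phi_\tau=\mathcal L\hat\phi+g,\qquad
\|g\|\leq C\sigma^{1/5}\bigl(\|\hat\phi\|+\|\hat\phi_X\|\bigr)+Ce^{-\sigma^{-6/5}/8}.
\]
The interval $|y-y_0|\leq K$ corresponds to $|X|\leq K\sqrt{3/\sigma}$. Proposition~\ref{prop:lower} thus gives $\|\hat\phi\|\geq e^{-C/\sigma}$, which absorbs the cutoff error. For large $\tau$ we obtain
\begin{equation}\label{eq:g}
\|g\|\leq Ce^{-\tau/15}\bigl(\|\hat\phi\|+\|\hat\phi_X\|\bigr).
\end{equation}

We now use the Dirichlet quotient, as in \cite{AN}. Put
\[
\mathcal N=\frac{\|\hat\phi_X\|^2}{\|\hat\phi\|^2},\qquad r=\frac{\mathcal L\hat\phi+\mathcal N\hat\phi}{\|\hat\phi\|}.
\]
Then
\[
\mathcal N'=-2\|r\|^2-2\frac{\langle g,r\rangle}{\|\hat\phi\|}\leq-\|r\|^2+Ce^{-2\tau/15}(1+\mathcal N).
\]
Hence $\mathcal N$ has a finite limit and $\int^\infty\|r\|^2d\tau<+\infty$. The distance from $-\mathcal N$ to the spectrum of $\mathcal L$ is at most $\|r\|$, so the limit is $n/2$ for some integer $n\geq0$. Since $(\log\|\hat\phi\|)'=-\mathcal N+o(1)$, we conclude from \eqref{eq:g} that
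\[
\|\hat\phi\|=e^{-n\tau/2+o(\tau)},\qquad \|g\|\leq Ce^{-(n/2+1/20)\tau}.
\]
Expand $\hat\phi$ in the basis $(h_j)$. Integrate the equations for the modes $j\leq n$ from $\tau=+\infty$, and apply Duhamel's formula forward in time to the modes $j>n$. This gives
\[
\|\hat\phi-c_0e^{-n\tau/2}h_n\|\leq Ce^{-(n/2+1/20)\tau}
\]
for some $c_0$. The growth rate of $\|\hat\phi\|$ excludes $c_0=0$. Since $e^{-n\tau/2}=\sigma^{3n/2}$, interior parabolic estimates complete the proof.
\end{proof}

\subsection{Barriers up to the singular time}

\begin{proposition}\label{prop:order}
There exist an integer $k\geq1$ and a constant $\gamma>0$ such that
\[
Z(Y_0+\xi)=(\gamma+o(1))\,\xi^{2k}\qquad\text{as }\xi\to0 .
\]
For every sufficiently small $r>0$, and for all $t$ sufficiently close to $T$, the function $E(t,\cdot)$ has exactly $2k$ zeros in $|\xi|\leq r$, and they are simple.
\end{proposition}

We call $k$ the \emph{order} of the singular particle $Y_0$.

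\begin{proof}
Let $z=b-\beta=b\beta E$, so that $z(T,\cdot)=Z$. In the variables $(t,Y)$,
\[
z_t=\mathcal Az:=\rho^2z_{YY}+\rho(\rho_Y+2wb)z_Y-P(b+\beta)z .
\]
Fix $r_0>0$ so small that \eqref{eq:b} applies for $|\xi|\leq r_0$ and $t$ near $T$. Let $n$ be as in Proposition~\ref{prop:mode}. By \eqref{eq:apriori}, \eqref{eq:b} and Proposition~\ref{prop:rho},
\begin{equation}\label{eq:Axi}
|\mathcal A\xi^d|\leq C_1\bigl(\sigma^2\xi^{-2}+\sigma^{-1/2}\bigr)\xi^d,\qquad 0<\xi\leq r_0,\quad n-2\leq d\leq n+1 .
\end{equation}
For $d=n,n+1$, define
\[
\psi_d^\pm=(1\mp\kappa)\xi^d,\qquad \kappa=3C_1\bigl(\sigma^3\xi^{-2}+\sigma^{1/2}\bigr).
\]
Then
\begin{align*}
\pm\partial_t\psi_d^\pm&=3C_1\bigl(3\sigma^2\xi^{-2}+\tfrac12\sigma^{-1/2}\bigr)\xi^d,\\
|\mathcal A\psi_d^\pm|&\leq C_1(1+\kappa)\bigl(\sigma^2\xi^{-2}+\sigma^{-1/2}\bigr)\xi^d .
\end{align*}
Thus $\psi_d^+$ is a supersolution and $\psi_d^-$ is a subsolution wherever $\kappa\leq1/2$.

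Fix $L>0$. For $|\xi|\leq L\sigma^{3/2}$, \eqref{eq:b} gives $b=(1+o(1))\sigma$ and $\rho=(1+o(1))m\sigma$. Hence
\[
z=(1+o(1))\phi,\qquad X=(1+o(1))\frac{\sqrt3\,\xi}{m\sigma^{3/2}}
\]
in this region. Put $\gamma=c_0(\sqrt3/m)^n$ and let $0<\varepsilon\leq1/8$. Since $h_n$ is monic, Proposition~\ref{prop:mode} allows us to choose first $L$ large and then $t_1$ near $T$ so that
\[
\Bigl|\frac z{\gamma\xi^n}-1\Bigr|\leq\varepsilon\qquad\text{for }|\xi|=L\sigma^{3/2},\quad t\geq t_1 .
\]
We can also arrange that $\kappa\leq\varepsilon$ in
\[
\mathcal O=\{t_1\leq t<T,\ L\sigma^{3/2}\leq\xi\leq r_0\}.
\]
For $C_\varepsilon$ large, the inequalities
\[
(1-3\varepsilon)\psi_n^--C_\varepsilon\psi_{n+1}^+\leq\frac z\gamma\leq(1+3\varepsilon)\psi_n^++C_\varepsilon\psi_{n+1}^+
\]
hold on the parabolic boundary of $\mathcal O$. On the curved part this follows from the choice of $L$. On the rest, $\xi$ is bounded below and $z$ is bounded. The comparison principle extends the inequalities to $\mathcal O$. The same argument applies to $(-1)^nz/\gamma$ for $\xi<0$, and therefore
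\begin{equation}\label{eq:outer}
\Bigl|\frac z{\gamma\xi^n}-1\Bigr|\leq3\varepsilon+C_\varepsilon|\xi|,\qquad L\sigma^{3/2}\leq|\xi|\leq r_0,\quad t\geq t_1 .
\end{equation}

Let $t\uparrow T$, then $\xi\to0$, and finally $\varepsilon\to0$. We obtain $Z=(\gamma+o(1))\xi^n$. Since $Z$ is continuous and nonnegative and $Z(Y_0)=0$, it follows that $n=2k\geq2$ and $\gamma>0$.

For the last assertion, take $\varepsilon=1/8$ and $r<\min\{r_0,1/(2C_\varepsilon)\}$. We may assume that the zeros of $h_{2k}$ lie in $|X|<\sqrt3L/m$. By \eqref{eq:outer}, $E$ has no zero in $L\sigma^{3/2}\leq|\xi|\leq r$. By Proposition~\ref{prop:mode}, it has exactly $2k$ zeros in $|\xi|\leq L\sigma^{3/2}$, all simple.
\end{proof}

\section{Back to Eulerian variables}\label{sec:euler}

\subsection*{Proof of Theorem~\ref{thm:class}}

\begin{proof}
Choose $T_0\geq T$ and $B$ as in \eqref{eq:B}. The rate \eqref{eq:rate} is part of \eqref{eq:apriori}. By Proposition~\ref{prop:order}, each point of the compact set $\Sigma$ is isolated. Hence
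\[
\Sigma=\{Y_1<\dots<Y_J\}.
\]
Let $k_j,\gamma_j,m_j$ be the associated constants, and set
\[
y_j(t)=\Phi(t,Y_j),\qquad \mu_j=m_j^{-1}\gamma_j^{-1/(2k_j)} .
\]
Outside any neighborhood of $\Sigma$, both $a$ and $1/\rho$ are bounded up to time $T$. Near $Y_j$, write
\[
Y-Y_j=(\sigma/\gamma_j)^{1/(2k_j)}s .
\]
By \eqref{eq:b} and Proposition~\ref{prop:order}, as $(t,Y)\to(T,Y_j)$,
\begin{equation}\label{eq:local}
\sigma a=\frac{1+o(1)}{1+s^{2k_j}},\qquad \rho=(1+o(1))\,m_j\sigma(1+s^{2k_j}).
\end{equation}
Since $\partial_Y\Phi=1/\rho$, integration gives
\begin{equation}\label{eq:coordinate}
\frac{\Phi(t,Y)-y_j(t)}{\lambda_j(t)}=(1+o(1))I_{k_j}(s).
\end{equation}

Fix $S>0$, and call $\{|s|\leq S\}$ the $j$th window. These windows are disjoint for $t$ near $T$. In the $j$th window, \eqref{eq:local} and \eqref{eq:coordinate} show that $\sigma a$ differs by $o(1)$ from the $j$th term of the sum in \eqref{eq:profile}. Outside that window the same term is at most $(1+S^{2k_j})^{-1}+o(1)$, because $\Phi(t,\cdot)$ is increasing and $F_{k_j}$ decreases on $[0,+\infty)$. Outside all windows,
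\[
|\sigma a|\leq C\max_j(1+S^{2k_j})^{-1}+o(1).
\]
Letting $t\uparrow T$ and then $S\to+\infty$ proves \eqref{eq:profile}.

By \eqref{eq:coordinate}, the integral of $1/\rho$ over a small fixed interval on either side of $Y_j$ is $(d_{k_j}+o(1))\lambda_j$. The regular particles contribute a bounded amount, while $\lambda_j\to+\infty$. Since $y_j=\int_0^{Y_j}\rho^{-1}dY$, this proves \eqref{eq:location}.

Finally, on compact subsets of $[0,Y_1)$ the functions $\Phi$ and $a$ converge uniformly as $t\uparrow T$. As $\xi=Y-Y_1\uparrow0$, their limits satisfy
\[
\Phi(T,Y)=\frac{(1+o(1))|\xi|^{1-2k_1}}{(2k_1-1)m_1\gamma_1},\qquad a(T,Y)=\frac{1+o(1)}{\gamma_1\xi^{2k_1}} .
\]
Thus $\Phi(T,\cdot)$ is a homeomorphism from $[0,Y_1)$ onto $[0,+\infty)$. This gives the locally uniform convergence to $a^*$. Eliminating $\xi$ gives \eqref{eq:final}.
\end{proof}

\section{Selection, stability and realization}\label{sec:select}

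Equation \eqref{eq:E} remains valid when $\bar a$ is replaced by any solution of
\begin{equation}\label{eq:ode}
\alpha'=\alpha^2+P .
\end{equation}
We may therefore count the zeros of $\alpha-a$ by Sturm's theorem, stated in Appendix~\ref{app}. We first record how this count behaves under perturbation.

\begin{lemma}\label{lem:limit}
Let $a$ be a singular solution. Let $a^i$ be solutions with admissible data such that $\|a_0^i-a_0\|_*\to0$.

\emph{(i)} One has $T^i\to T$. If $t_i\leq T^i$, $t_i\to T$ and $Y^i\to Y\in[0,+\infty]$, then
\[
(\rho^i,\rho^i_t)(t_i,Y^i)\longrightarrow(\rho,\rho_t)(T,Y).
\]

\emph{(ii)} Let $Y_0$ be a singular particle of $a$ of order $k$, and let $r>0$ be small. Let $\alpha^i$ be solutions of \eqref{eq:ode} that blow up at times $S^i\to T$. Then there is $t_1<T$ such that, for large $i$ and $t_1<t<\min\{T^i,S^i\}$, the function $\alpha^i-a^i$ has at most $2k$ zeros in $|Y-Y_0|\leq r$, counted with multiplicity.
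\end{lemma}

\begin{proof}
Condition \eqref{eq:B} holds with $T_0=T+1$ and a common $B$. For fixed $t<T$, continuous dependence gives $T^i>t$ for large $i$, and $M^i(t)\to M(t)$. If $t$ is near $T$, Proposition~\ref{prop:apriori} gives $T^i\leq t+2/M^i(t)$. Hence $T^i\to T$.

For $T'<T$, the functions $\rho^i$ and $\rho^i_t=-a^i\rho^i$ converge uniformly on $[0,T']\times[0,+\infty]$. By Proposition~\ref{prop:rho}, their variation on $[T',T^i]$ is uniformly small when $T'$ is near $T$ and $i$ is large. This proves (i).

The particles $Y_0\pm r$ are regular for $a$. By the convergence just proved, $a^i\leq C$ along them for $t<T^i$ and large $i$. Choose $t_1$ so close to $T$ that $\alpha^i>C$ on $[t_1,S^i)$ for large $i$, and that the last assertion of Proposition~\ref{prop:order} holds at $t_1$. At this time $\alpha^i-a^i\to E$ in $C^1([Y_0-r,Y_0+r])$. Hence $\alpha^i-a^i$ has exactly $2k$ zeros there for large $i$. Sturm's theorem gives (ii).
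\end{proof}

\subsection*{Proof of Theorem~\ref{thm:select}}

\begin{proof}
(i) The function $A$ solves \eqref{eq:ode} and is finite at $T$. Hence $\bar a>A$, and $\bar a$ extends backward to $[0,T)$. We claim that $\bar a>0$. This is clear if $A\geq0$. If $P\leq0$, a solution of \eqref{eq:ode} that is nonpositive at some time remains nonpositive, so it cannot blow up to $+\infty$.

Thus $E>0$ at the wall and for large $y$, uniformly on compact time intervals. Since $\bar a(0)>\max\{0,A(0)\}$, the function $E(0,\cdot)$ has at most $2N_0$ sign changes. By Proposition~\ref{prop:order}, $E(t,\cdot)$ has at least $2(k_1+\dots+k_J)$ zeros for $t$ near $T$. Sturm's theorem gives $k_1+\dots+k_J\leq N_0$. If $N_0=1$, then $J=k_1=1$, and the stated limit follows from \eqref{eq:profile} and \eqref{eq:location}.

(ii) Let $\|a_0^i-a_0\|_*\to0$. By Lemma~\ref{lem:limit}(i), $a^i$ is singular for large $i$, and its singular particles accumulate only at $Y_1,\dots,Y_J$. Apply Lemma~\ref{lem:limit}(ii) with $S^i=T^i$, and Proposition~\ref{prop:order} to $a^i$. For large $i$, the orders of the singular particles of $a^i$ near $Y_j$ add up to at most $k_j$. Summation over $j$ completes the proof.
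\end{proof}

\subsection*{Proof of Theorem~\ref{thm:exist}}

\begin{proof}
\noindent\textbf{Step 1. A family of data.}
For $\nu\in\mathbb R^{2k-1}$, let
\[
Q_\nu(s)=s^{2k}+\sum_{j=1}^{2k-1}\nu_js^j .
\]
Fix $\delta>0$ so small that, for $|\nu|\leq\delta$, one has $|Q_\nu|\leq3/4$ on $[-3/4,3/4]$ and $Q_\nu\geq\frac124^{-k}$ for $1/2\leq|s|\leq3/4$. Let $0\leq\zeta\leq1$ be a smooth cutoff equal to $1$ on $[-1/2,1/2]$ and supported in $[-3/4,3/4]$. For small $\epsilon>0$, put $s=\epsilon^{1/2}y-2$ and
\[
a_0(y)=\epsilon^{-1}\zeta(s)\bigl(1-Q_\nu(s)\bigr)-\tfrac12P(0)y^2\zeta(y)+A(0)\bigl(1-\zeta(\epsilon^{1/2}y/8)\bigr).
\]
These data are admissible. They satisfy \eqref{eq:B} with $T_0=1$ and with $B$ independent of $\epsilon$ and $\nu$. We label particles by $s=\epsilon^{1/2}Y-2$, and write $Y_0$ for the particle $s=0$. In Steps~1 and~2, $o(1)$ refers to $\epsilon\to0$ and is uniform in all other variables.

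Since $M(0)\geq1/\epsilon$, Proposition~\ref{prop:apriori} shows that the solution blows up at a time $T_\nu\leq\epsilon+C\epsilon^3$. By Lemma~\ref{lem:limit}, $T_\nu$ is continuous in $\nu$. Proposition~\ref{prop:rho} gives
\[
\rho=1-ta_0(Y)+o(1),\qquad \rho_t=-a_0(Y)+o(1).
\]
For $|s|\geq1/2$, it follows that $\rho\geq c$ and $a\leq C/\epsilon$. For $|s|\leq1/2$,
\begin{equation}\label{eq:inviscid}
\frac1\epsilon\Bigl(t+\frac1a\Bigr)=\frac1{1-Q_\nu(s)}+o(1),\qquad 0\leq t<T_\nu .
\end{equation}

For $t_*\in(0,T_\nu)$, let $\alpha_*$ be the solution of \eqref{eq:ode} with $\alpha_*(t_*)=a(t_*,Y_0)$. By \eqref{eq:inviscid}, $t+1/\alpha_*(t)=\epsilon(1+o(1))$ on $[0,t_*]$. Therefore
\begin{equation}\label{eq:sign}
\frac1\epsilon\Bigl(\frac1a-\frac1{\alpha_*}\Bigr)=\frac{Q_\nu(s)}{1-Q_\nu(s)}+o(1),\qquad 0\leq t\leq t_*,\quad |s|\leq\tfrac12 .
\end{equation}
At $t=0$ and for $|s|\leq1/2$, the function $\epsilon(\alpha_*-a)$ equals $Q_\nu$ plus a constant.

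\medskip\noindent\textbf{Step 2. A degree argument.}
Define the continuous map
\[
\mathcal F(t,\nu)=\bigl(\partial_y^ja(t,\Phi(t,Y_0))\bigr)_{1\leq j\leq2k-1},\qquad 0\leq t<T_\nu .
\]
The map $\mathcal F(0,\cdot)$ is a linear isomorphism. If $\mathcal F(t_*,\nu)=0$, then $\alpha_*-a$ has a zero of multiplicity at least $2k$ at $(t_*,Y_0)$.

We claim that, for small $\epsilon$, this cannot happen with $|\nu|=\delta$. Otherwise it happens along sequences $\epsilon_i\to0$ and $\nu^i\to\nu\neq0$. Let $j\leq2k-1$ be the least index with $\nu_j\neq0$. Choose $s_0\in(0,1/2)$ so that $Q_\nu^{(j)}\neq0$ on $[-s_0,s_0]$. Then $Q_\nu(\pm s_0)\neq0$ by Taylor's formula. For large $i$, \eqref{eq:sign} shows that $\alpha_*-a$ does not vanish on $s=\pm s_0$. By Rolle's theorem it has at most $j$ zeros in $[-s_0,s_0]$ at $t=0$. This contradicts Sturm's theorem.

Fix such a small $\epsilon$. For $0\leq\vartheta<1$, the maps $\nu\mapsto\mathcal F(\vartheta T_\nu,\nu)$ form a homotopy with no zero on $|\nu|=\delta$. Each of them therefore has a zero in $|\nu|<\delta$. Choose $\vartheta_i\uparrow1$ and corresponding zeros $\nu^i\to\nu^*$. Denote the solutions by $a^i$ and $a$, and put $t_i=\vartheta_iT_{\nu^i}$. Let $\alpha^i$ be the function $\alpha_*$ associated with $a^i$ and $t_i$.

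\medskip\noindent\textbf{Step 3. The limiting solution.}
By \eqref{eq:sign}, $\alpha^i-a^i>0$ on $s=\pm1/2$ for $t\leq t_i$. At $t=0$ this function has at most $2k$ zeros in $|s|\leq1/2$. Hence, at $t=t_i$, the zero of multiplicity $2k$ at $Y_0$ is its only zero in this interval, and $a^i\leq\alpha^i$ there. Outside the interval $a^i$ is bounded, whereas $M^i(t_i)\to+\infty$ by \eqref{eq:apriori}. Thus, for large $i$,
\[
a^i(t_i,Y_0)=M^i(t_i)\longrightarrow+\infty .
\]
It follows that $\rho^i(t_i,Y_0)\to0$, and that the blow-up time of $\alpha^i$ tends to $T_{\nu^*}$. By Lemma~\ref{lem:limit}(i), $Y_0$ is a singular particle of $a$. By Lemma~\ref{lem:limit}(ii), its order is at least $k$.

All singular particles of $a$ lie in $|s|<1/2$. Since $Y_0$ is singular, letting $t_*\uparrow T_{\nu^*}$ in \eqref{eq:sign} gives the same relation with $\bar a$ in place of $\alpha_*$. So $E>0$ on $s=\pm1/2$, and $E(0,\cdot)$ has at most $2k$ zeros in $|s|\leq1/2$. Sturm's theorem and Proposition~\ref{prop:order} show that the total order is at most $k$. Hence $Y_0$ is the only singular particle, and its order is $k$.
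\end{proof}

\appendix

\section{Standard parabolic facts}\label{app}

\subsection*{Local theory}
An admissible datum generates a unique maximal solution of \eqref{eq:axis} with the following properties.

\begin{enumerate}
\item For $T'<T$, the functions $a,a_y,a_{yy}$ are continuous on $[0,T']\times[0,+\infty)$, and $\|a(t,\cdot)-A(t)\|_*$ is bounded on $[0,T']$.
\item The solution is smooth except possibly at the corner $(0,0)$. All its $y$-derivatives are bounded when $t$ ranges over a compact subset of $(0,T)$.
\item If $T<+\infty$, then $a$ is unbounded.
\item Convergence of the data in $\|\cdot\|_*$ implies uniform convergence of the solutions on $[0,T']\times[0,+\infty)$, and smooth convergence on compact subsets of $(0,T)\times(0,+\infty)$.
\end{enumerate}

These properties follow from the usual iteration with frozen drift, and we indicate the two points specific to \eqref{eq:axis}. First, $|f|\leq y\sup|a|$. Hence the maximum principle holds for bounded solutions, and $Ce^{Ct}(1+y)^{-2}$ is a barrier. Applying it successively to
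\[
D(a-A)=(a-A)_{yy}+(a+A)(a-A)
\]
and to the two equations in \eqref{eq:wtheta} bounds $\|a-A\|_*$ as long as $a$ is bounded. Second, for two solutions,
\[
|(f^1-f^2)a_y^2|\leq\sup|ya_y^2|\,\sup|a^1-a^2| .
\]
The nonlocal term is thus Lipschitz in the supremum norm, which gives contraction, uniqueness and continuous dependence. Higher derivatives are controlled by Schauder estimates along the particle paths.

\subsection*{Sturm's theorem}
We use the following form of the results of Angenent \cite{Ang} and Chen \cite{Chen}. Let $z$ be continuous on $[t_1,t_2]\times[Y_-,Y_+]$ and solve
\[
z_t=c_2z_{YY}+c_1z_Y+c_0z
\]
for $t>t_1$. Assume that the coefficients are bounded, that they are smooth for $t>t_1$, and that $c_2$ has a positive lower bound. Assume also that $z$ does not vanish on $Y=Y_\pm$. Then, for $t_1<t\leq t_2$, the number of zeros of $z(t,\cdot)$, counted with multiplicity, is finite and does not exceed the number of sign changes of $z(t_1,\cdot)$.

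\end{document}
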